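\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\bz}{\boldsymbol{\zeta}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\allowdisplaybreaks

\begin{document}
\title{Discrepancy for convex bodies with algebraic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $d\ge3$ there are convex bodies with smooth,
positively curved, algebraic boundary whose lattice point discrepancy is
$O(R^{(d-1)/2+\eps})$ for all dilations $R\ge1$. This exponent is optimal. In
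dimensions three and four the bound holds for almost every body whose support
function is a spherical polynomial of a given large degree, and in dimension
three it is uniform over all translations. From dimension six on it fails for
every polynomial support function, and other algebraic families are used. The
main tool is a count of the long sums of values of rational functions that
nearly vanish, in a range where clearing denominators gives no information.
\end{abstract}
\maketitle

\section{Introduction}

The discrepancy of a convex body $B\subset\R^d$, dilated by $R\ge1$ and
translated by $-\z$, is
\[
D_R(\z)=\operatorname{card}\bigl(\Z^d\cap(RB-\z)\bigr)-R^d|B|.
\]
With the notation $e(s)=e^{2\pi is}$, its Fourier series on $\T^d$ is
\begin{equation}\label{series}
\sum_{\m\neq\mathbf0}R^d\,\widehat\chi_B(R\m)\,e(\m\cdot\z).
\end{equation}
We call $B$ \emph{regular} if the origin is an interior point and $\partial B$
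is $C^\infty$ with positive Gaussian curvature. For such a body the average
size of the discrepancy is known. The estimate
\[
\|D_R\|_{L^p(\T^d)}\le cR^{\frac{d-1}2}
\]
goes back to Kendall \cite{K} for $p=2$, and it holds for $p<2d/(d-1)$ by
\cite{BCGT}. The exponent cannot be lowered. Indeed $D_R(\mathbf0)$ is never
$o(R^{(d-1)/2})$, see \cite{Hl}, and if $d\not\equiv1\pmod4$ then, by
\cite[Theorem 5]{BCGT},
\begin{equation}\label{lower}
\|D_R\|_{L^1(\T^d)}\ge cR^{\frac{d-1}2}\qquad(R>2).
\end{equation}
Brandolini, Colzani, Gariboldi, Gigante and Travaglini \cite{BCGGT} have
described how the $L^p$ estimates change when the boundary has flat points.

Much less is known about individual values. For $p=\infty$ the methods of
\cite{BCGT,BCGGT} give at best Hlawka's exponent $d(d-1)/(d+1)$. M\"uller
\cite{M} and Guo \cite{G} have lowered it for all regular bodies. Guo's
exponent is $231/158$ for $d=3$, and it is larger than $d-2$ in every
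dimension. On the other hand, the estimate
\begin{equation}\label{optimal}
|D_R(\z)|\le c_\eps R^{\frac{d-1}2+\eps}
\qquad\text{for all }R\ge1\text{ and }\eps>0
\end{equation}
is conjectured for every regular body in $\R^3$ and, following G\"otze
\cite{Go}, for almost every ellipsoid in $\R^d$. For the ball in $\R^3$ the
known exponents exceed $1.3$, see \cite{HB,BK}. For almost every linear image
of a given body, Schmidt's theorem \cite{S} gives the exponent $d/2+\eps$.
Kelmer \cite{Ke} has proved G\"otze's conjecture along lacunary sequences of
dilations. Chamizo and Pastor \cite{CP} have reached the exponent $1+\eps$ for
certain bodies in $\R^3$ bounded by two paraboloids, which meet along an edge.

We know of no earlier example of a regular body with algebraic boundary that
satisfies \eqref{optimal}. Here we show that such bodies exist in every
dimension $d\ge3$, and that they are typical in simple families.

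Points of $\R^d$ are printed in boldface, and $n=d-1$. We write $U\lesssim V$
if $|U|\le cV$, where $c$ may depend on the fixed parameters but not on the
large variables $R,X,M$. The distance from $s$ to $\Z$ is $\|s\|$.

\section{Statements of the results}

A convex body is determined by its support function
$H(\bz)=\sup_{\z\in B}\z\cdot\bz$. We say that the support function is
\emph{polynomial of degree at most $\ell$} if it agrees on the unit sphere with
such a polynomial. We say that $B$ is \emph{algebraic} if $\partial B$ is real
analytic and is contained in an algebraic hypersurface.

\begin{definition}
Put
\[
Q(\bz)=|\bz|^2\quad\text{if }d=3,4,\qquad
Q(\bz)=\prod_{l=1}^d\bigl(|\bz|^2+\zeta_l^2\bigr)\quad\text{if }d\ge5.
\]
Let $q$ be the degree of $Q$, and let $\mathcal P_k$ be the space of real
forms of degree $qk+1$ on $\R^d$. Given the support function $H_0$ of a regular
body, set
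\[
H_P=H_0+\frac P{Q^k},\qquad P\in\mathcal P_k .
\]
We denote by $\Omega$ the set of those $P$ for which $H_P$ is the support
function of a regular body $B_P$.
\end{definition}

The set $\Omega$ is an open neighborhood of the origin in a finite dimensional
space, and it carries Lebesgue measure. The following is our main result.

\begin{theorem}\label{A}
For every $d\ge3$ there is $k_0=k_0(d)$ such that the following statements hold
for every $k\ge k_0$ and every $H_0$.

1) Let $\z\in\R^d$. For almost every $P\in\Omega$ the discrepancy of $B_P$
satisfies \eqref{optimal}.

2) Let $d=3$. For almost every $P\in\Omega$ and every $\eps>0$ there is $c$
such that the discrepancy of $B_P$ satisfies
\[
\sup_{\z\in\R^3}|D_R(\z)|\le cR^{1+\eps}\qquad\text{for all }R\ge1 .
\]
\end{theorem}

By \eqref{lower}, the bodies in point 2) satisfy
$\|D_R\|_{L^p(\T^3)}=R^{1+o(1)}$ in the whole range $1\le p\le\infty$.

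\begin{corollary}\label{B}
1) Let $d=3$ or $d=4$, and let $\ell\ge2k_0+1$. Almost every regular body with
polynomial support function of degree at most $\ell$ satisfies \eqref{optimal}
at $\z=\mathbf0$. If $d=3$ the bound is uniform in $\z$.

2) For every $d\ge3$, the regular algebraic bodies that satisfy
\eqref{optimal} at $\z=\mathbf0$ are dense, in the Hausdorff metric, among the
convex bodies containing the origin. Some of them have constant width.
\end{corollary}

One might expect point 1) to hold in all dimensions, as in G\"otze's
conjecture. This is false, which explains why $Q$ depends on the dimension.

\begin{theorem}\label{C}
Let $d\ge6$ and $\ell\ge0$. There is $\gamma>0$ such that every regular body
with polynomial support function of degree at most $\ell$ satisfies
\[
\limsup_{R\to+\infty}R^{-\frac{d-1}2-\gamma}\,|D_R(\mathbf0)|=+\infty .
\]
\end{theorem}

The difficulty in Theorem \ref{A} lies in the frequencies
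$|\m|\approx M=R^{1/A}$ with $A$ large. To control all dilations at once one
needs moments, with respect to $P$, whose order is a large multiple of $A$. Now
$A$ tends to infinity as $\eps\to0$, while the number of parameters stays
fixed. These moments count tuples for which the sums
$\sum_{i\le t}P(\m_i)/Q(\m_i)^k$ are small, though far larger than the
reciprocal of their common denominator. Proposition \ref{count} below shows
that there are hardly more such tuples than diagonal ones.

Our results do not single out an explicit body. The argument needs rational
perturbations in at least three variables, so it applies neither to ellipsoids
nor to the plane. We do not decide whether point 1) of the corollary holds for
$d=5$.

\section{Estimates for the exponential sums}

For $\m\in\Z^d\setminus\{\mathbf0\}$ let $\Lambda_\m$ be the linear functional
$P\mapsto P(\m)/Q(\m)^k$ on $\mathcal P_k$. Observe that
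$\Lambda_{j\m}=j\Lambda_\m$ for every integer $j\ne0$, positive or negative.
For a functional $\Lambda$ let $|\Lambda|_k$ be the maximum of $|\Lambda(P)|$
over the monomials $P\in\mathcal P_k$.

When $d=3$ we assign to each $\m$ a plane $\Pi(\m)=\Pi(-\m)$ through
$\mathbf0$ and $\m$ whose integer normal is as short as possible. By
Minkowski's theorem this normal has length $O(|\m|^{1/2})$. Hence only
$O(M^{3/2})$ planes are assigned to the vectors with $|\m|\le M$.

\begin{proposition}\label{count}
For every $d\ge3$ and $\eta>0$ there are integers $k,L,t_0$ with the following
property. If $t\ge t_0$ and $M\ge2$, the number of $t$-tuples of primitive
vectors $\m_i\in\Z^d$ such that $|\m_i|\le M$ and
\begin{equation}\label{small}
|\Lambda_{\m_1}+\dots+\Lambda_{\m_t}|_k\le M^{-\eta t}
\end{equation}
is at most $c_tM^{(d/2+\eta)t}$. When $d=3$ we count only the tuples in which
no plane is assigned to more than $t/L$ entries.
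\end{proposition}

The tuples made of opposite pairs show that $d/2$ is the best possible
exponent. For sums of reciprocals, nearly diagonal bounds are due to Karatsuba
and to Bourgain and Garaev, see \cite{BG}. They hold in the range where
clearing denominators yields an exact equation, and for \eqref{small} that
argument would need a tolerance of about $M^{-qkt}$. We remove most of the
denominators instead, with auxiliary polynomials constructed as in Siegel's
lemma. It will follow that a small random sample of a solution nearly
determines the rest of it.

\begin{proof}
Take $\delta>0$ small in terms of $d$ and $\eta$, and then $k$ large. Put
\[
\mu=\lceil\delta^{-1}\rceil,\quad r=\lceil4\delta^{-1}\log k\rceil,\quad
b=\Bigl\lfloor\frac k{2r}\Bigr\rfloor,\quad
\sigma=\Bigl\lfloor\frac k{2\mu}\Bigr\rfloor,\quad
L=\Bigl\lceil\frac{2b}\delta\Bigr\rceil .
\]
Finally take $t_0$ large. We may assume that $M$ is large in terms of $t$. In
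this proof $C$ depends only on $d$.

We use two standard facts about integers of size $M^{O_t(1)}$, valid for every
$\eps>0$. First, $O(M^\eps)$ of them have all their prime factors among those
of a given nonzero one. Second, a positive definite binary quadratic form with
such integers as coefficients represents any one of them $O(M^\eps)$ times.

Collect the entries that agree up to sign. This can happen in $O_t(1)$
patterns, and it turns the sum in \eqref{small} into
\[
\Lambda=\sum_{i=1}^sc_i\Lambda_{\m_i},\qquad c_i\in\Z,\quad0<|c_i|\le t,
\]
where, after relabeling, $\m_1,\dots,\m_s$ are pairwise non-parallel. At most
$(t-s)/2$ classes cancel completely, and they can be chosen in
$O(M^{d(t-s)/2})$ ways. So it suffices to show that there are
$O(M^{ds/2+C\delta t})$ choices for $\m_1,\dots,\m_s$. Write $Q_i=Q(\m_i)$, so
that $Q_i\le M^C$.

\smallskip
\emph{Step 1. Auxiliary polynomials.} Fix two coordinates $\alpha<\beta$. Give
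the variables $x,y,Y$ the weights $1,1,q$. There are at least $b^2/(2q)$
monomials of weight $b$. By the pigeonhole principle, for every
$I\subset\{1,\dots,s\}$ there is a nonzero $F_I\in\Z[x,y,Y]$, homogeneous of
weight $b$ and with coefficients bounded by $M^{Ckt/b^2}$, such that
\begin{equation}\label{aux}
F_I(m_{i\alpha},m_{i\beta},Q_i)\equiv0\pmod{Q_i^k}\qquad(i\in I).
\end{equation}
We select $F_I$ by a fixed rule that uses only the vectors $\m_i$ with
$i\in I$. Write
\[
F_I=Y^g\bigl(\psi_I(x,y)+Y\widetilde F(x,y,Y)\bigr),
\]
where $g\le b/2$ and $\psi_I=\psi_I^{\alpha\beta}$ is a nonzero binary form,
possibly constant. We abbreviate $\psi_I(m_\alpha,m_\beta)$ to $\psi_I(\m)$.

\smallskip
\emph{Step 2. The congruences spread to the other vectors.} Call a prime
\emph{frequent} if it divides more than $\mu$ of the $Q_i$. The product $W$ of
the frequent primes is at most $M^{C\delta t}$. For $i\ne j$ let $w_{ij}$ be
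the greatest common divisor of the $2\times2$ minors of $(\m_i,\m_j)$, so that
$1\le w_{ij}\le M^2$. Call a prime $p\mid Q_i$ \emph{close} for $i$ if
$v_p(w_{ij})\ge\sigma v_p(Q_i)$ for some $j\ne i$. Here $v_p$ is the $p$-adic
valuation.

Let $I$ be the random set that contains each index independently with
probability $\delta$. We claim that if $p\mid Q_i$, $p>t$, and $p$ is neither
frequent nor close for $i$, then
\begin{equation}\label{spread}
\operatorname{Prob}\bigl(p\nmid\psi_I(\m_i)\bigr)\le\delta^2 .
\end{equation}

Assume the contrary. If $E$ is a set of at least $4\delta^{-3}$ indices,
Chebyshev's inequality gives
$\operatorname{Prob}(|I\cap E|<\delta|E|/2)\le\delta^2$. Thus some $I$ with
$p\nmid\psi_I(\m_i)$ covers a proportion $\delta/2$ of $E$. By iteration we
obtain sets $I_1,\dots,I_r$ with $p\nmid\psi_{I_l}(\m_i)$ for every $l$, such
that the set $E$ of uncovered indices satisfies
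\[
|E|\le t(1-\delta/2)^r+4\delta^{-3}\le tk^{-2}+4\delta^{-3}.
\]
There are fewer than $\mu$ indices $j\ne i$ with $p\mid Q_j$. For each of them,
one of the minors of $(\bz,\m_j)$ is a linear form $\ell_j(\bz)$ with
$\ell_j(\m_j)=0$ and $v_p(\ell_j(\m_i))=v_p(w_{ij})$. Choose a coordinate $\nu$
with $p\nmid m_{i\nu}$, and define
\[
P(\bz)=\zeta_\nu^{\,h}\prod_j\ell_j(\bz)
\prod_{l=1}^rF_{I_l}\bigl(\zeta_\alpha,\zeta_\beta,Q(\bz)\bigr),
\]
where $h\ge0$ makes the degree equal to $qk+1$. This is possible because
$\mu+rb\le k$.

By \eqref{aux} the number $\Lambda(P)\prod_{j\in E}Q_j^k$ is an integer. By
\eqref{small} it is $O(M^\theta)$, where
\[
\theta=-\eta t+\mu+C\frac{rkt}{b^2}+C\frac tk+Ck\delta^{-3}.
\]
Since $rk/b^2\to0$ as $k\to\infty$, our choice of $k$ and $t_0$ gives
$\theta<0$. Hence $\Lambda(P)=0$.

The terms of $\Lambda(P)$ with $j\ne i$ are $p$-adic integers, because either
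$p\nmid Q_j$ or $P(\m_j)=0$. As $p\nmid c_i$, it follows that
$v_p(P(\m_i))\ge k\,v_p(Q_i)$. But the definition of $P$ gives
\[
v_p(P(\m_i))\le\Bigl(\mu\sigma+\frac{rb}2\Bigr)v_p(Q_i)\le\frac{3k}4\,v_p(Q_i).
\]
This contradiction proves \eqref{spread}.

\smallskip
\emph{Step 3. Choice of the sample.} Fix $i$. Attach each close prime to one
index $j$ that makes it close, and let $a_{ij}$ be the product of
$p^{\sigma v_p(Q_i)}$ over the primes attached to $j$. The numbers $a_{ij}$,
$j\neq i$, are pairwise coprime, and $a_{ij}\mid w_{ij}$. Let $f_i$ be the
product of $p^{v_p(Q_i)}$ over the primes $p\mid Q_i$ that fail to divide
$t!\,W\psi_I^{\alpha\beta}(\m_i)$ for at least one pair $\alpha<\beta$. We
claim that, with probability at least $1-C\delta$, one of the following holds:
\[
\text{(a)}\quad\prod_{j\in I\setminus\{i\}}a_{ij}>M^3,\qquad\qquad
\text{(b)}\quad f_i\le M^{2\delta}.
\]

Suppose first that the part of $Q_i$ composed of close primes is at least
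$M^\delta$. The logarithm to base $M$ of the product in (a) is a sum of
independent variables with values in $[0,2]$. Its mean is at least
$\delta^2\sigma$, and its variance is at most twice its mean. So (a) fails with
probability at most $8/(\delta^2\sigma)\le\delta$. In the opposite case the
close primes contribute less than $M^\delta$ to $f_i$. By \eqref{spread} the
other primes contribute on average at most $C\delta^2$ to $\log_Mf_i$. So (b)
fails with probability at most $C\delta$.

Therefore every solution admits a set $I$ with $|I|\le C\delta t$ such that all
but $C\delta t$ indices satisfy (a) or (b).

When $d=3$, the forms $Q$ and $\psi_I^{12}$ have at most $2b$ common zeros in
the complex projective plane. None of them is real, so each lies in exactly one
real plane through the origin. We call these planes \emph{special}. They are
assigned to at most $2bt/L\le\delta t$ of the vectors.

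\smallskip
\emph{Step 4. Counting.} There are $O_t(1)$ ways of specifying $I$ and the
type of each index. We then specify $W$, the vectors indexed by $I$, those
whose index satisfies neither (a) nor (b), and those with a special plane. This
can be done in $O(M^{C\delta t})$ ways, and it determines all the forms
$\psi_I^{\alpha\beta}$. It remains to show that every other vector $\m=\m_i$
has $O(M^{d/2+3\delta})$ possible values.

Assume (a). A prime factor of $a_{ij}$ divides $Q_i$ and $w_{ij}$, and hence it
divides the known number $Q_j$. So the $a_{ij}$ with $j\in I$ have $O(M^\eps)$
possible values. Fix them. Two candidates $\m,\m'$ are both multiples of $\m_j$
modulo $a_{ij}$. The minors of $(\m,\m')$ are then divisible by a number larger
than $M^3$, and so $\m'=\pm\m$.

Assume (b) and $d\ge4$. Only $O(1)$ primitive vectors annihilate all the forms
$\psi_I^{\alpha\beta}$. For any other vector we specify a pair with
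$\psi_I^{\alpha\beta}(\m)\ne0$, together with $m_\alpha$ and $m_\beta$. This
takes $O(M^2)$ choices. The prime factors of $Q_i/f_i$ now divide a known
nonzero integer, so $Q_i$ has $O(M^{2\delta+\eps})$ possible values. Each value
leaves $O(M^\eps)$ vectors. For $d=4$ this is the bound for sums of two
squares. For $d\ge5$ it is the divisor bound, since the factors of $Q(\m)$
determine $m_1^2,\dots,m_d^2$. As $2\le d/2$, this case is complete.

Assume (b) and $d=3$. We specify $\Pi(\m)$ in $O(M^{3/2})$ ways. Express the
restrictions of $Q$ and $\psi_I^{12}$ to this plane in a reduced basis of its
lattice. Since the plane is not special, the resultant $Z$ of the two
restrictions is a nonzero integer of size $M^{O_t(1)}$. Since $\m$ is
primitive, every prime dividing both $Q(\m)$ and $\psi_I^{12}(\m)$ divides $Z$.
Thus the prime factors of $Q_i/f_i$ divide $t!\,WZ$. Again $Q_i$ has
$O(M^{2\delta+\eps})$ possible values, and each is taken $O(M^\eps)$ times on
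the plane.
\end{proof}

From now on $\Omega_0$ is a compact subset of $\Omega$. The next lemma is the
usual passage from mean values to counting.

\begin{lemma}\label{mean}
Let $\{\Lambda_\nu\}$ be a finite family of real linear functionals on
$\mathcal P_k$, let $|c_\nu|\le1$, and let $|R|\ge X/2>0$. Then
\[
\int_{\Omega_0}\Bigl|\sum_\nu c_\nu e\bigl(R\Lambda_\nu(P)\bigr)\Bigr|^2dP
\lesssim\operatorname{card}\bigl\{(\nu,\nu'):
|\Lambda_\nu-\Lambda_{\nu'}|_k\le1/X\bigr\}.
\]
\end{lemma}

\begin{proof}
Majorize $\chi_{\Omega_0}$ by a nonnegative Schwartz function whose Fourier
transform is supported in $\{|\Lambda|_k\le1/2\}$, and expand the square.
\end{proof}

Write $\m=(u,h)$ with $u\in\Z^n$ and $h\in\Z$. Fix a smooth function $w$
supported in $[1/4,4]$, with $0\le w\le1$ and $w=1$ on $[1/2,2]$. For a
half-open dyadic cube $J\subset[-2,2)^n$ define
\[
S_J(R,\z,P)=\sum_hw(h/M)\sum_{u/h\in J}e\bigl(\m\cdot\z-RH_P(\m)\bigr).
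\]
For the rest of this section $X$ is large, $1\le M\le X^d$, and
\[
\lambda=M^{\frac{d+1}2},\qquad
\delta_0=\begin{cases}\max(M^{-1/2},X^{-1/4})&\text{if }d=3,\\
\max(M^{-1/2},X^{-1/2})&\text{if }d\ge4.\end{cases}
\]
Our aim is a bound close to $\lambda$. For small cubes no averaging is needed.

\begin{lemma}\label{smallcubes}
If the side $\delta$ of $J$ satisfies $1/X\le\delta\le\delta_0$, then
$S_J\lesssim\lambda\log^{2n}X$, uniformly for $X\le R\le4X$, $\z\in\R^d$ and
$P\in\Omega_0$.
\end{lemma}

\begin{proof}
If $\delta_0=M^{-1/2}$ the sum has $O(\lambda)$ terms. So assume
$M\delta_0^2>1$. The condition $u/h\in J$ consists of $2n$ sign conditions on
integral linear forms in $\m$, whose values are $O(X^{d+1})$. By Fourier
inversion each of them can be removed at the cost of a shift in $\z$ and a
factor $O(\log X)$. It is therefore enough to prove $S^*\lesssim\lambda$, where
$S^*$ is the sum with a smooth cutoff $\omega((u/h-y_0)/\delta_0)$ in place of
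that condition, and $y_0$ is the center of $J$.

The function $f(y)=H_P(y,1)$ has positive definite Hessian. Let $f^*$ be its
Legendre transform. Write $\z=(z,z_d)$ and $\xi_v=(z+v)/R$. Poisson summation
in $u$ gives
\[
S^*=\sum_{v\in\Z^n}\sum_hw(h/M)\,h^ne(hz_d)
\int\omega\Bigl(\frac{y-y_0}{\delta_0}\Bigr)
e\bigl(hR(\xi_v\cdot y-f(y))\bigr)dy .
\]
After rescaling, the large parameter in the integral is
$hR\delta_0^2\gtrsim X$. Integration by parts shows that the terms with
$|\xi_v-\nabla f(y_0)|\ge C\delta_0$ contribute $O(1)$. The other $v$ lie in a
ball $V$ of radius $O(X\delta_0)$. For these, stationary phase gives the value
$(hR)^{-n/2}e(hRf^*(\xi_v))b_v(h)$ for the integral, with
$b_v^{(j)}(h)\lesssim h^{-j}$. Summing over $h$ we get
\[
S^*\lesssim1+\lambda X^{-n/2}\sum_{v\in V}\bigl(1+M\|F(v)\|\bigr)^{-2},
\qquad F(v)=z_d+Rf^*(\xi_v).
\]
If $d\ge4$ then $V$ has $O(X^{n/2})$ points, and the proof is complete.

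If $d=3$ then $M\ge X^{1/2}$. A sum of two translated Fej\'er kernels majorizes
$(1+M\|s\|)^{-2}$ by a trigonometric polynomial of degree at most $X^{1/2}$
with coefficients $O(X^{-1/2})$. Replace $V$ by a smooth weight at scale
$X^{3/4}$. The Hessian of $F$ is comparable to $X^{-1}$ times the identity. So
for $l\ge1$ Poisson summation and stationary phase bound the weighted sum of
$e(lF(v))$ by $O((1+lX^{-1/4})^2X/l)$. Hence
\[
\sum_{v\in V}\bigl(1+M\|F(v)\|\bigr)^{-2}
\lesssim X^{-1/2}\Bigl(X^{3/2}+\sum_{1\le l\le X^{1/2}}
\bigl(X/l+lX^{1/2}\bigr)\Bigr)\lesssim X.\qedhere
\]
\end{proof}

The sums over separated cubes are almost independent functions of $P$. This is
the content of the next lemma.

\begin{lemma}\label{separated}
Let $r\ge1$, $k\ge r+25$ and $K\ge2$. Let $J$ have side $\delta\le1$, and let
$J_1,\dots,J_r\subset J$ be cubes of side $\delta/K$ whose projections on one
coordinate axis are at distance at least $\delta/K$ from each other. Given a
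functional $\Lambda$, let $N$ be the number of $r$-tuples $\m_i=(u_i,h_i)$ with
\[
M/4\le h_i\le4M,\qquad u_i/h_i\in J_i,\qquad
|\Lambda_{\m_1}+\dots+\Lambda_{\m_r}-\Lambda|_k\le1/X .
\]
Then the following bounds hold with $C=C(d,r)$, uniformly in $\delta$, $K$ and
$\Lambda$.

1) If $X\delta^{2r-2}\ge1$, then $N\lesssim K^C(1+X^{-1}\delta^{1-2r})$.

2) If $d=3$, $r=4$ and $X^{-1/4}\le\delta\le X^{-1/10}$, then
$N\lesssim K^CX^{-1}\delta^{-10}$.
\end{lemma}

\begin{proof}
Assume that the axis is the first one, and denote coordinates by superscripts.
Put $\sigma=\delta/K$, $y_i=u_i/h_i$ and $a_i=h_iQ(y_i,1)^{-k}\approx M$. Any
two solutions $(\m_i)$ and $(\m_i')$ satisfy
\begin{equation}\label{test}
\sum_{i=1}^r\bigl(a_ip(y_i)-a_i'p(y_i')\bigr)\lesssim1/X
\end{equation}
for all polynomials $p$ of degree at most $qk+1$ with bounded coefficients.

We choose $\m_r,\m_{r-1},\dots,\m_1$ in turn. Suppose that two solutions agree
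at the indices larger than $j$, and put
\[
\pi(y)=\prod_{i<j}\bigl(y^{(1)}-y_i^{(1)}\bigr)\bigl(y^{(1)}-y_i'^{(1)}\bigr).
\]
On $J_j$ we have $|\pi|\ge\sigma^{2j-2}$ and
$|\nabla\pi|\lesssim|\pi|/\sigma$. Apply \eqref{test} first to
$p=(y^{(l)}-y_j'^{(l)})\pi$ for $1\le l\le n$, and then to $p=\pi$. We obtain
\[
M|y_j-y_j'|\lesssim X^{-1}\sigma^{2-2j},\qquad
|a_j-a_j'|\lesssim X^{-1}\sigma^{1-2j}.
\]
The second bound then holds for $|h_j-h_j'|$ as well. So the number of choices
for $\m_j$ is
\[
\lesssim\bigl(1+X^{-1}\sigma^{1-2j}\bigr)\bigl(1+X^{-1}\sigma^{2-2j}\bigr)^n .
\]
The product of these bounds gives point 1).

In point 2), multiply $p$ by the Taylor polynomial of degree $40$ of $Q(y,1)^k$
at the center of $J$. Since $M\delta^{41}\le1/X$, we see that \eqref{test}
holds with $h_i,h_i'$ in place of $a_i,a_i'$ whenever $\deg p\le7$. We repeat
the above argument with polynomials in $y^{(1)}$ alone. It shows that the four
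pairs $(u_i^{(1)},h_i)$ can be chosen in
\[
\lesssim\prod_{j=0}^7\bigl(1+X^{-1}\sigma^{-j}\bigr)
\lesssim K^C\max\bigl(1,X^{-1}\delta^{-7},X^{-2}\delta^{-13},
X^{-3}\delta^{-18}\bigr)\le K^CX^{-1}\delta^{-10}
\]
ways. If two solutions share these pairs, the polynomial
$(y^{(2)}-y_j'^{(2)})\prod_{i\ne j}(y^{(1)}-y_i^{(1)})$ gives
$u_j^{(2)}-u_j'^{(2)}\lesssim X^{-1}\sigma^{-3}\le K^3$.
\end{proof}

We can now estimate the sums for all dilations at once.

\begin{proposition}\label{sums}
There is $k_0(d)$ with the following property. For $k\ge k_0$ and $\eps>0$
there is $a>0$ such that, for every unit cube $J_0$ as above and every
$\z_0\in\R^d$, all $P\in\Omega_0$ outside a set of measure $O(X^{-a})$ satisfy
\[
S_{J_0}(R,\z,P)\lesssim X^\eps\lambda
\qquad\text{for all }X\le R\le4X\text{ and }\z\in\mathcal Z .
\]
Here $\mathcal Z=\R^3$ if $d=3$, and $\mathcal Z=\{|\z-\z_0|\le X^a/M\}$ if
$d\ge4$.
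\end{proposition}

\begin{proof}
Let $k_1,L,t_0$ be the integers given by Proposition \ref{count} for
$\eta=1/(16(d+5))$. Choose an integer $A$ large in terms of these numbers. Put
$r_0=A+4$ and $k_0=\max(k_1,r_0+25)$. None of these choices depends on $\eps$.

\smallskip
\emph{Case 1: $M\le X^{1/A}$.} Group the terms according to the greatest common
divisor $j\le4M$ of the coordinates. Then $S_{J_0}=\sum_jS^{(j)}$, where
\[
S^{(j)}=\sum_{\m\text{ primitive},\ |\m|\le M_j}
c_\m\,e\bigl(-jR\Lambda_\m(P)\bigr),\qquad M_j=CM/j\ge2 .
\]
The coefficients satisfy $|c_\m|\le1$ and do not depend on $P$. Since
$\sum_jM_j^{(d+1)/2}\lesssim\lambda$, it suffices to bound each $S^{(j)}$ by
$O(X^\eps M_j^{(d+1)/2})$. This is trivial if $M_j\le X^{\eps/d}$.

Otherwise let $t$ be the largest multiple of $2L$ with
$M_j^{\eta t}\le X^{1/2}$. Since $A$ is large we have $t\ge\max(t_0,2L)$. It
follows that
\[
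M_j^t\ge X^{1/(4\eta)},\qquad t\le d/(\eta\eps).
\]
Multiplication by $Q^{k-k_1}$ embeds $\mathcal P_{k_1}$ in $\mathcal P_k$. So
the inequality $|\sum_i\Lambda_{\m_i}|_k\le1/X$ implies
$|\sum_i\Lambda_{\m_i}|_{k_1}\le M_j^{-\eta t}$.

Fix $R$ and $\z$. If $d\ge4$, Lemma \ref{mean} and Proposition \ref{count} give
\[
\int_{\Omega_0}|S^{(j)}|^t\,dP\lesssim M_j^{(d/2+\eta)t}.
\]
Hence $|S^{(j)}|\le M_j^{(d+1)/2}$ outside a set of measure
$O(M_j^{-t/4})=O(X^{-d-5})$.

If $d=3$, list the $O(M_j^{3/2})$ assigned planes in a fixed order. The terms
assigned to any one plane contribute $O(M_j^2)$. Suppose that
$|S^{(j)}|\ge C'LM_j^2$ with $C'$ large. By following the partial sums of the
real or imaginary part, we find $L$ disjoint intervals of the list whose
contributions $S_1,\dots,S_L$ all have modulus at least $M_j^2$. There are
$O(M_j^{3L})=O(X)$ possible systems of intervals. For each of them Lemma
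\ref{mean} and Proposition \ref{count} give
\[
\int_{\Omega_0}\prod_{l=1}^L|S_l|^{t/L}\,dP\lesssim M_j^{(3/2+\eta)t},
\]
because no plane occurs more than $t/L$ times in a term of the expanded
product. Hence $S^{(j)}\lesssim M_j^2$ outside a set of measure $O(X^{-d-4})$.

In both cases $S^{(j)}$ is periodic in $\z$, and its gradient in $(R,\z)$ is
$O(M^{d+1})=O(X)$. It is enough to control it on a net of $O(X^{d+2})$ points.
Summing over the net and over $j$, we obtain an exceptional set of measure
$O(X^{-1})$.

\smallskip
\emph{Case 2: $M>X^{1/A}$.} We use the decomposition of Bourgain and Guth
\cite{BGu}. Let $a$ be small in terms of $\eps$ and $d$, and let $K$ be the
power of $2$ in $[X^a,2X^a)$. Assume that $|S_{J_0}|\ge X^\eps\lambda$ at some
point $(R,\z,P)$. Divide a cube $J$ into $K^n$ equal cubes, and call one of
them, $J'$, \emph{significant} if $|S_{J'}|\ge K^{-n}|S_J|/2$. If at most
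$(2r_0)^n$ are significant, one of them has $|S_{J'}|\gtrsim|S_J|$, and we pass
to it.

Start from $J_0$. After at most $1+1/a$ such steps we would reach a cube with
side between $\delta_0/K$ and $\delta_0$, contradicting Lemma
\ref{smallcubes}. So the process stops at a cube $J$ of side $\delta>\delta_0$
with more than $(2r_0)^n$ significant subcubes. On some axis these have more
than $2r_0$ different projections. We can therefore choose
$J_1,\dots,J_{r_0}\subset J$, separated as in Lemma \ref{separated}, with
\[
|S_{J_i}(R,\z,P)|\ge X^{\eps/2}\lambda .
\]

If $d=3$ and $\delta\le X^{-1/10}$, put $r=4$. Otherwise let $r$ be the largest
integer such that $r\le r_0$ and $X\delta^{2r-2}\ge1$. In the latter case
$r\ge2$, and $r\ge6$ if $d=3$. Moreover
\begin{equation}\label{either}
X\delta^{2r}<1\qquad\text{or}\qquad X\le M^{r-4},
\end{equation}
according as $r<r_0$ or $r=r_0$. Put $T=S_{J_1}\cdots S_{J_r}$, and let $N$
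denote the corresponding bound in Lemma \ref{separated}. Each $S_{J_i}$ has
$O(M^d\delta^n)$ terms. So Lemma \ref{mean} gives, for $|R|\ge X/2$ and every
$\z$,
\begin{equation}\label{T}
\int_{\Omega_0}|T|^2\,dP\lesssim\lambda^{2r}(\delta^n/M)^rN .
\end{equation}
There are $O(1)$ values of $\delta$, and $O(K^C\delta^{-n})$ systems of cubes
for each value. By Chebyshev's inequality it suffices to prove
\begin{equation}\label{goal}
\Theta:=\delta^{-n}\lambda^{-2r}\int_{\Omega_0}
\sup_{X\le R\le4X,\ \z\in\mathcal Z}|T|^2\,dP\lesssim K^C .
\end{equation}
Indeed the exceptional set then has measure $O(K^CX^{-\eps})=O(X^{-a})$.

Let $d\ge4$. As a function of $(R,\z)$, the trigonometric sum $|T|^2$ has
frequencies $O(M)$. It is therefore equal to its convolution with a Schwartz
kernel of width $1/M$. Taking the supremum in \eqref{T} thus costs a factor
$O(XMK^d)$. The values $|R|<X/2$ are negligible here, by the decay of the
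kernel. We obtain
\[
\Theta\lesssim K^CM^{1-r}\delta^{n(r-1)}\bigl(X+\delta^{1-2r}\bigr)
\le K^CM^{1-r}\bigl(X\delta^{2r-2}+\delta^{-1}\bigr).
\]
Now \eqref{goal} follows from \eqref{either}, since $r\ge2$ and
$\delta^{-2}\le M$.

Let $d=3$. As a function of $\z$, the sum $T$ has $O(M^3\delta^2)$ frequencies.
Hence
\[
\sup_\z|T|^2\lesssim M^3\delta^2g(R),\qquad g(R)=\int_{\T^3}|T|^2\,d\z .
\]
On the vectors involved, $H_P$ differs from a linear function by
$O(M\delta^2)$. The linear function cancels in $g$, so the frequencies of $g$
are $O(M\delta^2)$. Since $M\delta^2\ge1$, the supremum in $R$ costs, as
before, a factor $O(XM\delta^2)$. Thus
\[
\Theta\lesssim XM^{4-r}\delta^{2r+2}N .
\]
If $r=4$ this is $O(K^C)$ by point 2) of Lemma \ref{separated}. Otherwise it is
at most $K^CM^{4-r}(X\delta^{2r+2}+\delta^3)$, and \eqref{either} applies.
\end{proof}

\section{Proofs of the results}

We recall the stationary phase expansion for a regular body with support
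function $H$ (see \cite{Hl}, \cite{He}, \cite[\S7.7]{Ho}). For $|\bz|\ge1$,
\begin{equation}\label{expansion}
\widehat\chi_B(\bz)=\mathcal A(\bz)\,e(-H(\bz))
+\overline{\mathcal A(-\bz)}\,e(H(-\bz)).
\end{equation}
Here $\mathcal A$ is a symbol of order $-(d+1)/2$, that is,
$\partial^\alpha\mathcal A(\bz)\lesssim|\bz|^{-(d+1)/2-|\alpha|}$. Up to a
symbol of order $-(d+3)/2$ it equals $c_d\,\kappa(\bz)^{-1/2}|\bz|^{-(d+1)/2}$,
where $c_d\ne0$ and $\kappa(\bz)$ is the Gaussian curvature at the point with
outer normal $\bz/|\bz|$.

We also use the standard smoothing of \eqref{series}, as in
\cite[\S4]{BCGGT}. Let $\varphi\ge0$ be smooth, with integral $1$ and support
in a small ball about the origin. For $0<\tau<1$ put
\[
D_{\tau,R}(\z)=R^d\sum_{\m\ne\mathbf0}\widehat\varphi(\tau\m)\,
\widehat\chi_B(R\m)\,e(\m\cdot\z).
\]
Then, by convexity,
\begin{equation}\label{smooth}
|D_R(\z)|\le cR^{d-1}\tau+\max_\pm|D_{\tau,R\pm\tau}(\z)| .
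\end{equation}

\begin{proof}[Proof of Theorem \ref{A}]
Fix $\eps>0$ and a compact set $\Omega_0\subset\Omega$. Let $X$ run over the
powers of $3/2$, and let $M\le X^d$ run over the powers of $2$. We apply
Proposition \ref{sums}, with $\z_0$ equal to the given translation, to the
$4^n$ unit cubes in $[-2,2)^n$. We do the same after every signed permutation
of the coordinates, which leaves $Q$ unchanged. For each $X$ the exceptional
sets have total measure $O(X^{-a}\log X)$. By the Borel--Cantelli lemma, almost
every $P\in\Omega_0$ avoids all of them when $X$ is large. Fix such a $P$.

Let $\tau=X^{-(d-1)/2}$ and $X\le R\le4X$. By \eqref{expansion},
\[
D_{\tau,R}(\z)=2R^d\operatorname{Re}\sum_{\m\ne\mathbf0}
\widehat\varphi(\tau\m)\,\mathcal A(R\m)\,e\bigl(\m\cdot\z-RH_P(\m)\bigr).
\]
Decompose this sum with a smooth partition of unity. Up to a signed
permutation, each piece is supported where $M/2\le h\le2M$ and
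$u/h\in(-2,2)^n$. The pieces with $M>X^d$ contribute $O(1)$, by the decay of
$\widehat\varphi$. In the other pieces the amplitude has the form
$(RM)^{-(d+1)/2}G(\m/M)$, where $G$ has fixed compact support and uniformly
bounded derivatives of each order. By Fourier inversion such a piece equals
\[
(RM)^{-\frac{d+1}2}\sum_{J_0}\int_{\R^d}\widehat G(\bz)\,
S_{J_0}(R,\z+\bz/M,P)\,d\bz .
\]
The region $|\bz|>X^a$ is negligible, so the piece is $O(R^{-(d+1)/2}X^\eps)$.
Summing the $O(\log X)$ pieces gives
\[
D_{\tau,R}(\z)\lesssim X^{\frac{d-1}2+\eps}\log X,
\]
uniformly in $\z$ if $d=3$. By \eqref{smooth} the same bound holds for
$D_R(\z)$ when $2X\le R\le3X$, and these intervals cover all large $R$. To
conclude, let $\eps\to0$ along a sequence and exhaust $\Omega$ by countably
many compact sets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
If $d=3$ or $d=4$, then $Q=1$ on the unit sphere. Hence $\mathcal P_{k_0}$ is a
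subspace of the space of spherical polynomials of degree at most $\ell$.
Theorem \ref{A} applies on every coset that contains the support function of a
regular body, and Fubini's theorem gives point 1).

Every convex body containing the origin is a limit of regular bodies. By
approximation in $C^2$ on the sphere, these can be taken with polynomial
support functions. Let $H_0$ be such a function. The boundary of $B_P$ is the
diffeomorphic image of the unit sphere under $\nabla H_P$, which agrees there
with a rational map without poles. So $B_P$ is algebraic, and Theorem \ref{A}
provides arbitrarily small $P$ for which \eqref{optimal} holds. Finally
$P/Q^k$ is odd. Thus for $H_0(\bz)=|\bz|$ every body $B_P$ has constant width
$2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We combine positivity with Dirichlet's box principle, in the manner of the
classical $\Omega$-results (see \cite{So}). Assume that
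$D_R(\mathbf0)\lesssim R^{(d-1)/2+\gamma}$ for some $\gamma>0$. We shall bound
$\gamma$ from below in terms of $d$ and $\ell$.

Choose a Schwartz function $\phi$ on $\R$ such that $\widehat\phi\ge0$ has
compact support in $(0,+\infty)$, and $\widehat\phi\ge1$ at the values taken by
$H$ on the unit sphere. Let $\chi$ be smooth, supported in $[-1,1]$, and equal
to $1$ near $0$. For a large integer $M$ put
\[
G(\rho)=\sum_{\m\ne\mathbf0}b_\m\,e(-\rho H(\m)),\qquad
b_\m=\kappa(\m)^{-1/2}|\m|^{-\frac{d+1}2}\,\widehat\phi\bigl(H(\m)/M\bigr)\ge0 .
\]
For $\rho\ge M^d$ we have
\[
\int R^{-\frac{d-1}2}D_R(\mathbf0)\,\chi(R-\rho)\,M\phi\bigl(M(R-\rho)\bigr)\,dR
=c_d\,G(\rho)+O(1).
\]
To see this, replace $D_R$ by $D_{\tau,R}$, insert \eqref{expansion}, integrate
term by term, and let $\tau\to0$. In the leading terms $\chi$ can be removed
with a total error $O(1)$. The conjugate leading terms then vanish, because of
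the support of $\widehat\phi$. After integration by parts, the terms of lower
order contribute $O(\rho^{-1}M^{(d-3)/2})$. Our assumption therefore gives
\begin{equation}\label{Gupper}
G(\rho)\lesssim\rho^\gamma\qquad(\rho\ge M^d).
\end{equation}

Since $d\ge5$, the sphere $|\m|=M$ contains $\gtrsim M^{d-2}$ lattice points.
Hence
\[
\beta:=\sum_{|\m|=M}b_\m\gtrsim M^{\frac{d-5}2},\qquad
G(0)\lesssim M^{\frac{d-1}2}\lesssim M^2\beta .
\]
On this sphere $H(\m)=\sum_{|\alpha|\le\ell}\theta_\alpha\m^\alpha$. The real
numbers $\theta_\alpha$ depend on $M$, and the $\m^\alpha$ are integers of
modulus at most $M^\ell$. Let $T=M^3$. If $C=C(d,\ell)$ is large, the box
principle gives distinct multiples $\rho_1,\dots,\rho_T$ of $M^d$ in $[0,M^C]$
such that $\|(\rho_i-\rho_j)\theta_\alpha\|\le M^{-\ell-1}$ for all
$i,j,\alpha$. Then
\[
\sum_{i,j}G(\rho_i-\rho_j)
=\sum_{\m\ne\mathbf0}b_\m\Bigl|\sum_ie(-\rho_iH(\m))\Bigr|^2\ge\tfrac12\,\beta T^2 .
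\]
The terms with $i=j$ contribute $TG(0)\lesssim\beta T^2/M$. So some $\rho$ in
$[M^d,M^C]$ satisfies $|G(\rho)|\gtrsim\beta\gtrsim M^{1/2}$, where we used
$d\ge6$. By \eqref{Gupper} this forces $\gamma\ge1/(2C)$. The theorem holds for
every smaller positive $\gamma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} C. Bellotti, B. Kerr, \emph{On the Gauss sphere problem},
arXiv:2610.29636.

\bibitem{BG} J. Bourgain, M. Z. Garaev, \emph{Sumsets of reciprocals in prime
fields and multilinear Kloosterman sums}, arXiv:1211.4184.

\bibitem{BGu} J. Bourgain, L. Guth, \emph{Bounds on oscillatory integral
operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011),
1239--1295.

\bibitem{BCGGT} L. Brandolini, L. Colzani, B. Gariboldi, G. Gigante,
G. Travaglini, \emph{Discrepancy for convex bodies with isolated flat points},
arXiv:1807.07059.

\bibitem{BCGT} L. Brandolini, L. Colzani, G. Gigante, G. Travaglini,
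\emph{$L^p$ and Weak-$L^p$ estimates for the number of integer points in
translated domains}, arXiv:1503.06719.

\bibitem{CP} F. Chamizo, C. Pastor, \emph{Lattice points in elliptic
paraboloids}, arXiv:1611.04498.

\bibitem{Go} F. G\"otze, \emph{Lattice point problems and the central limit
theorem in Euclidean spaces}, Proceedings of the International Congress of
Mathematicians, Vol. III, Berlin, 1998.

\bibitem{G} J. Guo, \emph{On lattice points in large convex bodies}, Acta
Arith. 151 (2012), 83--108.

\bibitem{HB} D. R. Heath-Brown, \emph{Lattice points in the sphere}, in Number
Theory in Progress, Vol. 2, de Gruyter, 1999.

\bibitem{He} C. S. Herz, \emph{Fourier transforms related to convex sets}, Ann.
of Math. 75 (1962), 81--92.

\bibitem{Hl} E. Hlawka, \emph{\"Uber Integrale auf konvexen K\"orpern I, II},
Monatsh. Math. 54 (1950), 1--36, 81--99.

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential
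Operators I}, Springer, 1983.

\bibitem{Ke} D. Kelmer, \emph{On the mean square of the remainder for the
Euclidean lattice point counting problem}, arXiv:1512.06012.

\bibitem{K} D. G. Kendall, \emph{On the number of lattice points inside a
random oval}, Quart. J. Math. Oxford 19 (1948), 1--26.

\bibitem{M} W. M\"uller, \emph{Lattice points in large convex bodies}, Monatsh.
Math. 128 (1999), 315--330.

\bibitem{S} W. M. Schmidt, \emph{A metrical theorem in geometry of numbers},
Trans. Amer. Math. Soc. 95 (1960), 516--529.

\bibitem{So} K. Soundararajan, \emph{Omega results for the divisor and circle
problems}, Int. Math. Res. Not. (2003), no. 36, 1987--1998.

\end{thebibliography}
\end{document}
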